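\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ch}{{\rm ch}}
\newcommand{\ach}{\widehat{\rm ch}}
\newcommand{\aTd}{\widehat{\rm Td}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\tw}{{\rm tw}}

\begin{document}

\title{A modularity theorem for the arithmetic Lefschetz-Riemann-Roch formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} To a generically smooth family of arithmetic schemes with an action of $\mu_n$, we attach a $q$-series with coefficients in the arithmetic Chow ring of the base. The coefficients are direct images, analytic torsion included, of the graded bundles of functions and of divided power differential operators on the space of arcs. We prove that the part of degree $p$ of this series becomes a modular form of weight $p$ when an explicit non-holomorphic term is added. The substitution $\tau\mapsto-1/\tau$ exchanges it with a non-equivariant series of the same kind on the fixed point scheme. The $R$-genus of Gillet-Soul\'e and Bismut, harmonic numbers included, appears as a constant term at one cusp, and gamma quotients of Gross-Deligne type appear at the other. No other additive genus is compatible with this modularity.

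\tableofcontents

\section{Introduction}
The purpose of this article is to show that the arithmetic Riemann-Roch and Lefschetz formulas compute the constant terms of modular forms whose other Fourier coefficients are again arithmetic direct images. This accounts for the shape of the transcendental term in these formulas. We begin by recalling that term and the other places where it has been met.

Let $f:X\to Y$ be a flat and generically smooth morphism of regular projective schemes over $\Z$, with relative tangent bundle $T$. The arithmetic Riemann-Roch theorem (cf. \cite{GS4,GRS}) reads
\begin{equation}\label{i1}
\ach(f_*x)=f_*\big(\aTd(T)\,(1-a(R(T)))\,\ach(x)\big),
\end{equation}
where $R$ is the additive genus given by the series
\begin{equation}\label{i2}
R(x)=\sum_{k\ {\rm odd}}\Big(2\zeta'(-k)+\zeta(-k)\big(1+\tfrac12+\cdots+\tfrac1k\big)\Big)\frac{x^k}{k!}.
\end{equation}
H. Gillet, C. Soul\'e and D. Zagier found (\ref{i2}) by computing the analytic torsion of projective spaces in \cite{GS3}. J.-M. Bismut obtained it again from harmonic oscillators, guided by an analogy with loop spaces, and he found its equivariant version $R_g$ (cf. \cite{Bi1,Bi2}).

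The genus $R_g$ is the correction term in the arithmetic Lefschetz formula of K. K\"ohler and D. Roessler \cite{KR}. S. Tang extended this formula to families in \cite{T1} and to higher arithmetic K-groups in \cite{T2}. Its interest for number theory, stressed in the introduction of \cite{T2}, comes from the derivatives of $L$-functions contained in $R_g$. They led V. Maillot and D. Roessler to their results on the Gross-Deligne conjecture and to their conjectures on Artin $L$-functions (cf. \cite{MR1,MR2}).

Constants like $2\zeta'(-1)+\zeta(-1)$ also occur in S. Kudla's program (cf. \cite{Ku,KRY,BBK}). There they belong to the constant term of the derivative of an Eisenstein series, whose other coefficients are heights of special cycles on a Shimura variety. A general arithmetic scheme has no special cycles. One may still ask whether (\ref{i1}) belongs to a modular generating series.

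For the classical Riemann-Roch theorem the answer is given by elliptic genera (cf. \cite{Wi,Za,Hi,Gr}): the Bernoulli numbers of the Todd class are the constant terms of Eisenstein series. Secondary versions built from eta invariants were studied in \cite{BN,HZ,GJ}, and these are the closest relatives of our result that we know. They take values modulo integral series and do not involve derivatives of $L$-functions.

Let us now describe the main result. Suppose for a moment that $f$ is smooth. In local coordinates, an arc in a fibre is a series $x_0+x_1t+x_2t^2+\cdots$. The functions on the space of arcs form a filtered algebra with graded algebra $\bigotimes_{m\geq1}{\rm Sym}\,T^\vee$. We give it the $L^2$-metric of the Gaussian measure $\exp(-\sum m|x_m|^2)$, and we tensor it with its graded dual, the algebra of divided power differential operators. After a twist by exterior powers of an auxiliary bundle $V$, we get a series $\Theta$ of classes in $\widehat K_0(X,\mu_n)$. Over $\C$ and without its metrics, $\Theta$ is Witten's bundle. Arcs with fractional exponents give a second series $\Theta^\tw$ on the fixed point scheme. Put
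$$\Phi=\ach_g(f_*\Theta),\qquad \Phi^\tw=\ach({f_{\mu_n}}_*\Theta^\tw).$$
Our main theorem (Theorem~\ref{main}) states that the parts of degree $p$ of $\Phi$ and $\Phi^\tw$ are the holomorphic parts of explicit real-analytic modular forms $F_p$ and $F_p^\tw$ of weight $p$, and that
\begin{equation}\label{i3}
F_p(-1/\tau)=\tau^pF_p^\tw(\tau).
\end{equation}
Equation (\ref{i3}) is a fixed point formula. It compares equivariant analytic torsion on $X$ with ordinary analytic torsion on $X_{\mu_n}$. Neither $R_g$ nor the inverse of $\lambda_{-1}$ of the conormal bundle enters the definition of the two series. The ground state of $\Theta^\tw$ is normalized by quotients $\Gamma(1-\theta)/\Gamma(\theta)$. In the converse direction, we prove that modularity fails if $R_g$ is replaced by any other additive genus (Theorem~\ref{converse}).

Here is the simplest case. Let $X$ be an arithmetic surface with a hermitian square root of its canonical bundle, and take $n=1$ and $V=0$. Then $\adeg\Phi_1$ is a generating series of degrees of determinants of cohomology with their Quillen metrics, and
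\begin{multline*}
\eta^2\,\adeg\Phi_1=\adeg\ach_2(T)\Big(\zeta(-1)+2\sum_{m,j\geq1}j\,q^{mj}\Big)\\
-\frac{\deg T_\C}{2}\Big(2\zeta'(-1)+\zeta(-1)+2\sum_{m,j\geq1}j\log\frac mj\;q^{mj}\Big).
\end{multline*}
Up to sign, the last bracket is the holomorphic part of the derivative of the Eisenstein series of weight $2$. Its constant term comes from the $R$-genus. The terms $\log m$ come from the Gaussian measure, and the terms $\log j$ come from the norms of monomials and of divided powers.

The proof combines the formulas of \cite{KR,T1,GRS}, a computation of the arithmetic Chern character of $\Theta$, and the classical Fourier expansion of Eisenstein series (cf. \cite{LR} for their Taylor coefficients). The idea of the series $\Theta^\tw$ is borrowed from the twisted sectors of orbifold theory (cf. \cite{DFMS,BL}), and quotients of gamma values are familiar there as well. What is new is that the integral structure and the metric of the arc space supply exactly the Fourier coefficients which complete $R_g$ to a modular object. We do not obtain a new proof of (\ref{i1}), and we do not prove the conjectures of \cite{MR2} for non-abelian characters. We do show that the formula behind their abelian case is the constant term of an identity of Kudla's type (Corollary~\ref{derham}).

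The article is organized as follows. In Section 2, we recall the fixed point formula and compute the arithmetic Chern character of Fock bundles, allowing bad reduction. In Section 3, we introduce the elliptic $R$-genus. In Section 4, we state and prove the modularity theorem, two special cases and the converse. Section 5 is an appendix containing the Fourier expansions.

\section{Arithmetic K-theory of Fock bundles}

\subsection{Arithmetic K-groups and the fixed point formula}
An \emph{arithmetic scheme} is a regular scheme which is projective and flat over $\Z$. We write $e(z)=e^{2\pi iz}$, we fix $n\geq1$, and we let $g=e(1/n)\in\mu_n(\C)$. Every $\mu_n$-action is assumed to admit an equivariant very ample invertible sheaf. We denote by $\widehat K_0(X,\mu_n)$ the equivariant arithmetic K-group of \cite{KR}.

For an arithmetic scheme $Z$, let $a$ be the usual map from forms to the arithmetic Chow ring, and let $\omega$ be the curvature map. We define $A(Z)=\bigoplus A^p(Z)$ as the quotient of $\widehat{\rm CH}(Z)_\Q\otimes_\Q\C$ by the relations $a(c\eta)\otimes1=a(\eta)\otimes c$ for $c\in\R$. It is a graded $\C$-algebra with pull-backs and direct images. The degree $\adeg$ identifies $A^1({\rm Spec}\,\Z)$ with $\C$ and sends $a(c)$ to $c/2$. We shall use the following facts from \cite{GS1,GS2}.
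\begin{itemize}
\item[(A1)] One has $x\cdot a(\eta)=a(\omega(x)\eta)$. In particular $a(\eta)a(\eta')=0$ if $\eta$ is closed.
\item[(A2)] Multiplying the hermitian form of a line bundle by a constant $c>0$ adds $-a(\log c)$ to $\widehat c_1$.
\item[(A3)] A class $x\in A(Z\times\PP^1)$ with $\omega(x)=0$ has the same restriction at $0$ and at $\infty$.
\item[(A4)] Pull-back to a flag bundle is injective, by the projection formula.
\end{itemize}

A \emph{hermitian complex} on $X$ is a bounded complex $C$ of equivariant vector bundles whose cohomology on $X(\C)$ is a vector bundle in degree $0$, endowed with an invariant hermitian metric. Choose metrics on the terms of $C$, take their alternating sum, and correct it by the Bott-Chern class of $C_\C$. This gives a class $[C]\in\widehat K_0(X,\mu_n)$. It does not depend on the chosen metrics, and it is invariant under quasi-isomorphisms which are isometries over $\C$. We call $C$ \emph{two-term} if it lies in degrees $-1$ and $0$.

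A series $\varphi(x)=c\exp(\sum_{k\geq1}c_kx^k/k!)$ defines the multiplicative class $c^{{\rm rk}\,C}\exp(\sum c_k\ach_k(C))$. A series $P(x)=\sum c_kx^k/k!$ defines the additive closed form $P(C)=\sum c_k\ch_k(C)$. If $\mu_n$ acts trivially on $Z$, a hermitian complex on $Z$ is the sum of its eigencomplexes $C^\zeta$ for $g$. For $j\geq1$ we set
$$\psi_j(C)=\sum_\zeta\zeta^j\sum_{k\geq0}j^k\,\ach_k(C^\zeta),\qquad \ach_g(C)=\psi_1(C).$$

Let $L(\zeta,s)=\sum_{j\geq1}\zeta^jj^{-s}$ be the Lerch zeta function. We put $L_k(\zeta,s)=L(\zeta,s)+(-1)^kL(\zeta^{-1},s)$ and $H_k=1+\frac12+\cdots+\frac1k$, with $H_0=0$.

\begin{defn}
Bismut's equivariant $R$-series is
$$R(\zeta,x)=\sum_{k\geq1}\Big(L_k'(\zeta,1-k)+\tfrac12H_{k-1}L_k(\zeta,1-k)\Big)\frac{x^{k-1}}{(k-1)!},$$
where the derivative is taken in $s$.
\end{defn}

This is the series $\widetilde R(\zeta,x)-\widetilde R(1/\zeta,-x)$ of \cite[Section 4.1]{T2}, and $R(1,x)$ is (\ref{i2}).

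From now on, $f:X\to Y$ is an equivariant morphism of arithmetic schemes which is smooth over the generic fibre, and the action on $Y$ is trivial. We write $Z=X_{\mu_n}$ and $h=f_{\mu_n}:Z\to Y$. We assume that $f$ and $h$ are flat, and we fix an invariant K\"ahler metric on $X(\C)$. The cotangent complex $\Omega$ of $f$ is then a two-term hermitian complex. Put $T=\Omega^\vee$ and $I=\{\frac1n,\frac2n,\ldots,1\}$. For $\theta\in I$, let $T_\theta$ be the summand of $T|_Z$ on which $g$ acts by $e(\theta)$. Thus $T_1$ is the tangent complex of $h$, and the other $T_\theta$ are the eigenbundles of the normal bundle of $Z$.

Let $\aTd_g(T)$ be the product of the multiplicative class of $T_1$ for $x/(1-e^{-x})$ and of the multiplicative classes of the other $T_\theta$ for $(1-e(-\theta)e^{-x})^{-1}$. Let $R_g(T)=\sum_\theta R(e(\theta),T_\theta)$. The direct image $f_*$ on arithmetic K-groups is defined by $L^2$-metrics and equivariant analytic torsion forms.

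\begin{thm}\label{LRR}
For every $x\in\widehat K_0(X,\mu_n)$, the following identity holds in $A(Y)$:
$$\ach_g(f_*x)=h_*\Big(\aTd_g(T)\,\big(1-a(R_g(T))\big)\,\ach_g(x|_Z)\Big).$$
\end{thm}

For $n=1$ this is the main theorem of \cite{GRS}. In general it is the combination of that theorem with the fixed point formula of \cite{KR} and \cite{T1}; see \cite[Section 6]{MR2}.

\subsection{The arithmetic Chern character of a Fock bundle}
For a hermitian space $E$, we give $\Lambda^iE$ the determinant metric and $S^iE$ the \emph{Fock metric}
$$\langle v_1\cdots v_i,w_1\cdots w_i\rangle=\sum_{\sigma\in\mathfrak S_i}\prod_l\langle v_l,w_{\sigma(l)}\rangle.$$
Let $K=[K^{-1}\to K^0]$ be a two-term hermitian complex with cohomology $E$ over $\C$. Its derived symmetric and exterior powers are the Koszul complexes
\begin{align*}
S^iK&=[\Lambda^iK^{-1}\to\cdots\to K^{-1}\otimes S^{i-1}K^0\to S^iK^0],\\
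\Lambda^iK&=[\Gamma^iK^{-1}\to\cdots\to K^{-1}\otimes\Lambda^{i-1}K^0\to\Lambda^iK^0],
\end{align*}
where $\Gamma^i$ denotes divided powers. They are hermitian complexes with cohomology $S^iE$ and $\Lambda^iE$ over $\C$.

\begin{defn}\label{fock}
For a rational number $m>0$, let $K_{(m)}$ be $K$ with its hermitian form divided by $m$. We set
$$\mathsf S_m(K)=\sum_{i\geq0}[S^iK_{(m)}]\,q^{mi},\qquad \Lambda_m(K)=\sum_{i\geq0}(-1)^i[\Lambda^iK]\,q^{mi}.$$
The series $\mathsf S_m^\vee(K)$ and $\Lambda_m^\vee(K)$ are obtained by replacing each of these complexes by its dual, with the dual metric.
\end{defn}

If $K$ is a vector bundle, then $\mathsf S_m(K)$ consists of the polynomial functions on $K^\vee$, with the $L^2$-metric of the probability measure proportional to $e^{-m|x|^2}$. The series $\mathsf S_m^\vee(K)$ consists of the divided powers of $K^\vee$.

\begin{prop}\label{chfock}
Let $K$ be a two-term hermitian complex on an arithmetic scheme $Z$ with trivial action. Write $\psi_j=\psi_j(K)$ and $\psi_j^\vee=\psi_j(K^\vee)$. Then
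\begin{align*}
\ach_g\,\mathsf S_m(K)&=\exp\Big(\sum_{j\geq1}\frac{\psi_j}{j}q^{mj}\Big)\Big(1+\sum_{j\geq1}\log\frac mj\;a(\omega(\psi_j))\,q^{mj}\Big),\\
\ach_g\,\mathsf S_m^\vee(K)&=\exp\Big(\sum_{j\geq1}\frac{\psi^\vee_j}{j}q^{mj}\Big)\Big(1-\sum_{j\geq1}\log\frac mj\;a(\omega(\psi_j^\vee))\,q^{mj}\Big),\\
\ach_g\,\Lambda_m(K)&=\exp\Big(-\sum_{j\geq1}\frac{\psi_j}{j}q^{mj}\Big),\qquad
\ach_g\,\Lambda^\vee_m(K)=\exp\Big(-\sum_{j\geq1}\frac{\psi^\vee_j}{j}q^{mj}\Big).
\end{align*}
\end{prop}
\begin{proof}
Firstly, let $K$ be a line bundle and put $v=\psi_1q^m$, so that $v^j=\psi_jq^{mj}$. The bundle $S^iK_{(m)}$ is $K^{\otimes i}$ with its hermitian form multiplied by $i!/m^i$. By (A2),
$$\ach_g\,\mathsf S_m(K)=\sum_{i\geq0}v^i\Big(1+\sum_{j=1}^ia\big(\log\tfrac mj\big)\Big)=\frac1{1-v}\Big(1+\sum_{j\geq1}a\big(\log\tfrac mj\big)v^j\Big).$$
By (A1) this is the first formula. For the dual, the constant $i!/m^i$ is inverted, which gives the second formula. The last two are clear. Both sides of each formula are multiplicative for orthogonal direct sums of bundles: on the left because $S(E\oplus E')\cong SE\otimes SE'$ and its exterior analogue are isometries, and on the right by (A1). So the formulas hold for orthogonal sums of line bundles.

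Secondly, fix one of the formulas and let $\Delta(K)$ be the difference of its two sides. It commutes with pull-back. The Chern connections of $S^iE$ and $\Lambda^iE$ are induced by that of $E$, so $\omega(\Delta(K))=0$. Let $K$ be a vector bundle. By (A4), we may assume that each eigenbundle has a filtration with invertible quotients. The usual deformation over $\PP^1$ joins an extension to the orthogonal sum of its two ends. By (A3) it does not change $\Delta$, so $\Delta(K)=0$.

Finally, let $K$ be general, and choose metrics on $K^{-1}$ and $K^0$. Expand $[S^iK]$, $[\Lambda^iK]$ and $[K]$ by their definitions, and apply the case of vector bundles to $K^0$, $K^{-1}$ and their duals. The terms outside the image of $a$ cancel, and we get $\Delta(K)=a(\eta)$. Here $\eta$ is a universal expression in the Chern forms and the Bott-Chern classes of the graded sequence
$$0\to K^{-1}_\C\to K^0_\C\to E\to0$$
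and of its Koszul complexes. This expression is defined, modulo ${\rm Im}\,\partial+{\rm Im}\,\bar\partial$, for any such sequence on any complex manifold. It commutes with pull-back and satisfies $dd^c\eta=0$. Hence it is unchanged by deformations over $\PP^1$, as in the proof of \cite[Theorem 1.29]{BGS}.

To prove that $\eta=0$, we may therefore assume that the sequence is orthogonally split. After passing to a flag bundle, we may also assume that $K^{-1}_\C$ and $E$ are orthogonal sums of line bundles. Each augmented Koszul complex is now an orthogonal sum of monomials in these line bundles, tensored with fixed exact complexes of hermitian vector spaces. So $\eta$ is a power series in their first Chern forms, whose coefficients depend only on $m$, the ranks and the weights.

Evaluate this power series on a product of projective spaces over $\Z$, taking the bundles $\mathcal O(1)$ of the factors as the line bundles and the split complex as $K$. There $K$ is quasi-isomorphic over $\Z$ to a vector bundle, so $a(\eta)=0$. Multiply by monomials in the classes $\widehat c_1(\mathcal O(1))$ and take degrees. Since the dimensions of the factors are arbitrary, all coefficients of the power series vanish.
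\end{proof}

\section{The elliptic $R$-genus}

\subsection{Eisenstein series and their derivatives}
Let $\tau$ be in the upper half plane, $y={\rm Im}\,\tau$ and $q^\nu=e(\nu\tau)$. We put $\ell(y)=\log(4\pi y)+\gamma$, where $\gamma$ is Euler's constant.

\begin{defn}
Let $F=\sum_\nu c_\nu(y)q^\nu$ be a periodic smooth function of $\tau$. Suppose that $c_\nu(y)=c_\nu+c_\nu'\ell(y)+o(1)$ as $y\to\infty$, for every $\nu$. Then $F^+=\sum c_\nu q^\nu$ is called the \emph{holomorphic part} of $F$.
\end{defn}

In all our statements $F$ is given by an explicit formula, and so is $F-F^+$.

For $k\geq1$ and $u=(\alpha,\beta)\in(\Q/\Z)^2$, consider the Eisenstein series
$$E_k(\tau,u,s)=\frac{\Gamma(k+s)}{(-2\pi i)^k}\Big(\frac y\pi\Big)^s\sum_{\substack{(m,l)\in u+\Z^2\\(m,l)\neq0}}\frac1{(m\tau+l)^k\,|m\tau+l|^{2s}}.$$
It converges for ${\rm Re}\,s>1$, and its continuation is holomorphic at $s=0$ (see the Appendix). We write
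$$E_k(\tau,u,s)=G_k(\tau,u)+G_k'(\tau,u)\,s+O(s^2).$$
Reindexing the sum shows that, for $\sigma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in{\rm SL}_2(\Z)$,
\begin{equation}\label{trans}
G_k(\sigma\tau,u)=(c\tau+d)^kG_k(\tau,u\sigma),\qquad G'_k(\sigma\tau,u)=(c\tau+d)^kG'_k(\tau,u\sigma).
\end{equation}

\begin{defn}
The \emph{elliptic $R$-series} is
$$\mathbf R_u(x)=-\sum_{k\geq1}G_k'(\tau,u)\frac{x^{k-1}}{(k-1)!}.$$
\end{defn}

In the rest of this section, $\zeta=e(\beta)$ and $\theta\in(0,1]$ is the representative of $\alpha$. A sum or product over $m\equiv\pm\alpha$ runs over the \emph{positive} elements of $\pm\alpha+\Z$. We put
$$c_k(u)=\begin{cases}\frac12L_k(\zeta,1-k),&\alpha=0,\\ (\frac12-\theta)\delta_{k,1},&\alpha\neq0,\end{cases}
\qquad
I_k(v)=\begin{cases}\int_0^\infty\big((1+t)^{k-1}-1\big)e^{-vt}\frac{dt}t,&v>0,\\[1mm] \int_1^\infty(t-1)^{k-1}e^{vt}\frac{dt}t,&v<0.\end{cases}$$

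\begin{thm}\label{eis}
{\rm (i)} One has
$$G_k(\tau,u)=\frac{\delta_{k,2}}{4\pi y}+c_k(u)+\sum_\pm(\pm1)^k\sum_{m\equiv\pm\alpha}\sum_{j\geq1}\zeta^{\pm j}j^{k-1}q^{mj}.$$
{\rm (ii)} The holomorphic part of the elliptic $R$-series is
$$\mathbf R_u^+(x)=\rho_u(x)+\sum_{m\equiv\alpha}\sum_{j\geq1}\log\frac mj\;\zeta^je^{jx}q^{mj}-\sum_{m\equiv-\alpha}\sum_{j\geq1}\log\frac mj\;\zeta^{-j}e^{-jx}q^{mj},$$
where $\rho_u(x)=R(\zeta,x)$ if $\alpha=0$, and $\rho_u(x)=\log\big(\Gamma(1-\theta)/\Gamma(\theta)\big)$ if $\alpha\neq0$.

\noindent{\rm (iii)} One has
$$G_k'-(G_k')^+=\kappa\,c_k(u)\ell(y)+b_k(y)+\sum_\pm(\pm1)^k\sum_{m\equiv\pm\alpha}\sum_{j\neq0}\zeta^{\pm j}|j|^{k-1}I_k(4\pi mjy)\,q^{mj}.$$
Here $\kappa=1$ if $\alpha=0$ and $\kappa=-1$ otherwise. The function $b_k(y)=O(y^{-1}\log y)$ is given in the Appendix.
\end{thm}

The proof is given in Section 5. We shall also need to multiply these expansions.

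\begin{lem}\label{product}
Let $\varphi=\sum_{i=0}^N\varphi_iy^{-i}$, where the $\varphi_i$ are periodic, holomorphic on the upper half plane and meromorphic at $q=0$. Then $\varphi^+=\varphi_0$ and $(\varphi\,G_k')^+=\varphi_0\,(G_k')^+$.
\end{lem}
\begin{proof}
The first assertion is clear. Write $G'_k=\sum c_\nu(y)q^\nu$ and fix a Fourier coefficient of $\varphi_iG_k'$. Only finitely many indices $\nu\geq0$ contribute to it. For $\nu<0$ and $y\geq1$, Theorem~\ref{eis} (iii) gives $c_\nu(y)=O(|\nu|^ke^{-4\pi|\nu|y})$. The $\nu$-th coefficient of $\varphi_i$ is $O(e^{\nu})$. So the total contribution of the negative indices tends to $0$ as $y\to\infty$. Since $\ell(y)/y\to0$, the terms with $i\geq1$ do not affect the holomorphic part.
\end{proof}

\subsection{Theta functions}
Let $B_2(\theta)=\theta^2-\theta+\frac16$, and define
$$\vartheta_u(x)=q^{B_2(\theta)/2}e^{(\theta-\frac12)x}\prod_{i\geq0}\big(1-\zeta e^xq^{i+\theta}\big)\big(1-\zeta^{-1}e^{-x}q^{i+1-\theta}\big).$$
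Put $\varepsilon=1$ if $u=0$ and $\varepsilon=0$ otherwise. Let $\vartheta_u^*(\tau)$ be the value of $\vartheta_u(x)/x^\varepsilon$ at $x=0$. It vanishes nowhere, and $\vartheta_0^*=\eta^2$ is the square of Dedekind's function.

\begin{lem}\label{theta}
{\rm (i)} One has
$$\vartheta_u(x)=\vartheta_u^*\,x^\varepsilon\exp\Big(\frac{x^2}{8\pi y}-\sum_{k\geq1}G_k(\tau,u)\frac{x^k}{k!}\Big).$$
{\rm (ii)} For $\theta\in I$, the function $\vartheta^*_{(0,\theta)}$ is modular of weight $\varepsilon$ for $\Gamma(12n^2)$, and
$$\vartheta^*_{(0,\theta)}(-1/\tau)=e^{\pi i(\frac12-\theta)}\,\tau^\varepsilon\,\vartheta^*_{(\theta,0)}(\tau).$$
\end{lem}
\begin{proof}
(i) We compare $-\partial_x\log(\vartheta_u/x^\varepsilon)$ with Theorem~\ref{eis} (i). The positive powers of $q$ agree by the geometric series. If $\alpha\neq0$, both constant terms are $\frac12-\theta$. If $\alpha=0$, we use the expansion
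$$\sum_{i\geq0}L(\zeta,-i)\frac{x^i}{i!}=\frac{\zeta e^x}{1-\zeta e^x}+\frac\varepsilon x.$$
It gives
$$\sum_{k\geq1}c_k(u)\frac{x^{k-1}}{(k-1)!}=\frac12\cdot\frac{1+\zeta e^x}{1-\zeta e^x}+\frac\varepsilon x=-\partial_x\log\frac{e^{x/2}-\zeta^{-1}e^{-x/2}}{x^\varepsilon},$$
as required.

(ii) For $\theta=1$ these are the transformation laws of $\eta^2$. For $\theta\neq1$, the function $\vartheta^*_{(0,\theta)}$ is a constant multiple of a Siegel function of level $n$, so it is invariant under $\Gamma(12n^2)$ (cf. \cite[Chapter 2, \S1]{KL}). Let
$$\mathcal J(z,\tau)=2\sin(\pi z)\,q^{1/12}\prod_{m\geq1}(1-e(z)q^m)(1-e(-z)q^m)$$
be the quotient of Jacobi's odd theta function by $\eta$. Then
$$\vartheta^*_{(0,\theta)}=ie^{-\pi i\theta}\mathcal J(\theta,\tau),\qquad \vartheta^*_{(\theta,0)}=-iq^{\theta^2/2}\mathcal J(\theta\tau,\tau).$$
It remains to put $z=\theta\tau$ in Jacobi's formula $\mathcal J(z/\tau,-1/\tau)=-ie^{\pi iz^2/\tau}\mathcal J(z,\tau)$.
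\end{proof}

\section{The modularity theorem}

\subsection{The statement}
Let $f:X\to Y$ and $h:Z\to Y$ be as in Section 2.1. Let $W$ be a two-term hermitian complex on $X$, and put $V=W^\vee$. We define $V_\theta$ in the same way as $T_\theta$, and we write $\Omega_\theta$ and $W_\theta$ for the duals of $T_\theta$ and $V_\theta$. The ranks of $T$, $V$, $T_\theta$, $V_\theta$ are locally constant functions, denoted by $d$, $r$, $d_\theta$, $r_\theta$. We make two assumptions:
\begin{itemize}
\item[(a)] $W_1$ is quasi-isomorphic to a vector bundle;
\item[(b)] an equivariant hermitian line bundle $L$ on $X$ is given, with $2\widehat c_1(L)=\widehat c_1(V)-\widehat c_1(T)$ in $A^1(Z)$.
\end{itemize}
Let $\lambda$ be the eigenvalue of $g$ on $L|_Z$.

Such data exist for every $f$. Indeed, after replacing $n$ by a multiple, we can choose a character $\chi$ of $\mu_n$ such that $V=T\otimes\chi$ has $V_1=0$, and take $L$ trivial. This case corresponds to Hirzebruch's elliptic genus. The case $V=0$ corresponds to the Witten genus.

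\begin{defn}\label{series}
Put $\Lambda_0(W)=\sum_i(-1)^i[\Lambda^iW]$. On $X$, we define
$$\Theta=q^{(r-d)/12}\,[L]\,\Lambda_0(W)\prod_{m\geq1}\mathsf S_m(\Omega)\,\mathsf S^\vee_m(\Omega)\,\Lambda_m(W)\,\Lambda_m^\vee(W).$$
On $Z$, forgetting the group action, we define
$$\Theta^\tw=\lambda w\,q^{\nu_0}\,[\mathcal V]\,\Lambda_0(W_1)\prod_{\theta\in I}\Big(\prod_{m\equiv\theta}\mathsf S_m^\vee(\Omega_\theta)\Lambda_m^\vee(W_\theta)\prod_{m\equiv-\theta}\mathsf S_m(\Omega_\theta)\Lambda_m(W_\theta)\Big).$$
Here
$$\nu_0=\frac12\sum_\theta(r_\theta-d_\theta)B_2(\theta),\qquad w=\prod_\theta e^{\pi i(\frac12-\theta)(r_\theta-d_\theta)}.$$
The ground state $\mathcal V$ is the hermitian $\Q$-line bundle $\bigotimes_\theta(\det V_\theta\otimes\det\Omega_\theta)^{\theta-1/2}$, with its hermitian form multiplied by
$$\prod_{\theta\neq1}\Big(\frac{\Gamma(1-\theta)}{\Gamma(\theta)}\Big)^{d_\theta}.$$
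The \emph{arithmetic elliptic genus} and its \emph{twisted sector} are the $q$-series
$$\Phi=\ach_g(f_*\Theta),\qquad\Phi^\tw=\ach(h_*\Theta^\tw),$$
with coefficients in $A(Y)$.
\end{defn}

\begin{rem}
(i) The class $[\mathcal V]\in\widehat K_0(Z)_\Q$ is the one whose arithmetic Chern character is $\exp\widehat c_1(\mathcal V)$.

(ii) If $W$ is not a vector bundle, the sum $\Lambda_0(W)$ may be infinite. We then compute each coefficient of $\Phi$ with $\sum(-t)^i[\Lambda^iW]$ in its place. We shall see that the result is a rational function of $t$ without pole at $t=1$, and we take its value there.
\end{rem}

Next we write down the modular forms. For a family $\mathbf u=(u_\theta)_{\theta\in I}$ of points of $(\Q/\Z)^2$, we set
\begin{align*}
\mathcal E_{\mathbf u}&=\widehat c_{r_1}(V_1)\prod_\theta(\vartheta^*_{u_\theta})^{r_\theta-d_\theta}\cdot\exp\Big(\sum_\theta\sum_{k\geq1}G_k(\tau,u_\theta)\big(\ach_k(T_\theta)-\ach_k(V_\theta)\big)\Big),\\
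\mathbf R_{\mathbf u}&=\sum_\theta\mathbf R_{u_\theta}(T_\theta).
\end{align*}
We write $\mathcal E$, $\mathbf R$ for the family $u_\theta=(0,\theta)$, and $\mathcal E^\tw$, $\mathbf R^\tw$ for the family $u_\theta=(\theta,0)$. Finally, we put
$$F=h_*\big(\lambda\,\mathcal E\,(1-a(\mathbf R))\big),\qquad F^\tw=h_*\big(\lambda w\,\mathcal E^\tw(1-a(\mathbf R^\tw))\big).$$
These are functions of $\tau$ with values in a finite-dimensional subspace of $A(Y)$. A subscript $p$ denotes the component in $A^p(Y)$.

\begin{thm}\label{main}(modularity)
Let notations and assumptions be as above.

{\rm (i)} The holomorphic parts of $F$ and $F^\tw$ are $\Phi$ and $\Phi^\tw$.

{\rm (ii)} For every $p\geq0$, the functions $F_p$ and $F^\tw_p$ are modular of weight $p$ for $\Gamma(12n^2)$, and
$$F_p(-1/\tau)=\tau^pF_p^\tw(\tau).$$

{\rm (iii)} Suppose that $\ach_2(T)=\ach_2(V)$ on $Z$, which holds for $V=T\otimes\chi$. Then
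$$F-\Phi=-a\Big(\int_{Z(\C)/Y(\C)}\lambda\,\omega(\mathcal E)\,(\mathbf R-\mathbf R^+)\Big),$$
and similarly for $F^\tw-\Phi^\tw$. In particular, the non-holomorphic parts depend only on ordinary characteristic classes over $\C$ and on the functions of Theorem~\ref{eis} (iii).
\end{thm}

\subsection{Proof of the statement}
Firstly, we compute $\aTd_g(T)\,\ach_g(\Theta|_Z)$ by Proposition~\ref{chfock}. Each formula of that proposition is the product of an exponential and of a factor $1+a(\cdot)$, and we treat these two kinds of factors separately.

The exponentials are multiplicative classes. Write $\zeta=e(\theta)$. On $T_\theta$, the series $\mathsf S_m^\vee(\Omega)$ and $\mathsf S_m(\Omega)$ give the classes of $(1-\zeta e^xq^m)^{-1}$ and $(1-\zeta^{-1}e^{-x}q^m)^{-1}$. On $V_\theta$, the series $\Lambda_m^\vee(W)$ and $\Lambda_m(W)$ give the classes of $1-\zeta e^xq^m$ and $1-\zeta^{-1}e^{-x}q^m$.

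In the same way, $\sum(-t)^i[\Lambda^iW]$ gives the class of $1-t\zeta^{-1}e^{-x}$ on $V_\theta$. For $\theta\neq1$, this is a rational function of $t$ whose only possible finite pole is $t=\zeta$. For $\theta=1$, it is a polynomial by (a). Its value at $t=1$ is the product of $\widehat c_{r_1}(V_1)$ and the class of $(1-e^{-x})/x$. With Theorem~\ref{LRR}, this justifies our convention on $\Lambda_0(W)$.

By (b), the factor $q^{(r-d)/12}[L]$ gives $\lambda$, the class of $q^{1/12}e^{x/2}$ on $V$, and the inverse class on $T$. Now multiply all these classes and $\aTd_g(T)$. By the product defining $\vartheta_u$, the result is $\lambda\,\mathcal H$, where $\mathcal H$ is the product of $\widehat c_{r_1}(V_1)$, of the classes of $\vartheta_{(0,\theta)}(x)/x^\varepsilon$ on the $V_\theta$, and of the inverse classes on the $T_\theta$. The function $\mathcal H$ is holomorphic in $\tau$ and meromorphic at $q=0$. Lemma~\ref{theta} (i) gives
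\begin{equation}\label{anomaly}
\mathcal E=\mathcal H\cdot\exp\Big(\frac{\ach_2(T)-\ach_2(V)}{4\pi y}\Big).
\end{equation}

By (A1), the product of the remaining factors with $1-a(R_g(T))$ is
$$1-a\Big(R_g(T)+\sum_{m,j\geq1}\log\frac mj\;\omega\big(\psi_j(T)-\psi_j(\Omega)\big)\,q^{mj}\Big).$$
On $T_\theta$, the form $\omega(\psi_j(T)-\psi_j(\Omega))$ is the additive form of $\zeta^je^{jx}-\zeta^{-j}e^{-jx}$. So Theorem~\ref{eis} (ii), for $u=(0,\theta)$, identifies the last display with $1-a(\mathbf R^+)$. Applying Theorem~\ref{LRR} to each coefficient of $\Theta$, we get
\begin{equation}\label{phi}
\Phi=h_*\big(\lambda\,\mathcal H\,(1-a(\mathbf R^+))\big).
\end{equation}

Secondly, we apply Theorem~\ref{LRR} with $n=1$ to $h$ and to $\Theta^\tw$. The tangent complex is now $T_1$. The factor $q^{\nu_0}[\mathcal V]$ gives the class of $q^{B_2(\theta)/2}e^{(\theta-1/2)x}$ on $V_\theta$ and the inverse class on $T_\theta$. By (A2), it also gives the factor
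$$1-a\Big(\sum_{\theta\neq1}d_\theta\log\frac{\Gamma(1-\theta)}{\Gamma(\theta)}\Big).$$
The exponentials of Proposition~\ref{chfock} supply all the factors of $\vartheta_{(\theta,0)}$ which contain a positive power of $q$. The only other factor is $1-e^{-x}$, for $\theta=1$. It is supplied by $\Lambda_0(W_1)$ on $V_1$ and by the Todd class on $T_1$. So the product of the multiplicative classes is the class $\mathcal H^\tw$ defined like $\mathcal H$, with $(\theta,0)$ in place of $(0,\theta)$. It is related to $\mathcal E^\tw$ as in (\ref{anomaly}).

It remains to collect the terms in the image of $a$. The ground state gives the terms $\rho_{(\theta,0)}(T_\theta)$ for $\theta\neq1$, and the ordinary $R$-genus of $T_1$ gives the term for $\theta=1$. The series $\mathsf S_m^\vee(\Omega_\theta)$ for $m\equiv\theta$ and $\mathsf S_m(\Omega_\theta)$ for $m\equiv-\theta$ give the two sums of Theorem~\ref{eis} (ii). Hence
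\begin{equation}\label{phitw}
\Phi^\tw=h_*\big(\lambda w\,\mathcal H^\tw\,(1-a((\mathbf R^\tw)^+))\big).
\end{equation}
The exponential in (\ref{anomaly}) is a polynomial in $1/y$ with constant term $1$. So (i) follows from (\ref{phi}), (\ref{phitw}) and Lemma~\ref{product}. Under the hypothesis of (iii) we have $\mathcal E=\mathcal H$ and $\mathcal E^\tw=\mathcal H^\tw$, and (iii) follows as well.

Finally, we prove (ii) on each connected component of $Z$. In $\mathcal E\,(1-a(\mathbf R))$, the function $G_k$ multiplies a class $\ach_k$, and $G_k'$ multiplies a class $a(\ch_{k-1})$. Both classes have degree $k$. The map $h_*$ lowers degrees by $d_1$, and $\widehat c_{r_1}(V_1)$ has degree $r_1$. So the contribution of our component to $F_p$ is
$$\prod_\theta(\vartheta^*_{(0,\theta)})^{r_\theta-d_\theta}$$
times a polynomial in the $G_k$ and $G_k'$ which is homogeneous of weight $p+d_1-r_1$. By Lemma~\ref{theta} (ii), the product has weight $r_1-d_1$ for $\Gamma(12n^2)$. By (\ref{trans}), the polynomial is modular for $\Gamma(n)$. The total weight is $p$.

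The matrix $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ sends $(0,\theta)$ to $(\theta,0)$, and the roots of unity in Lemma~\ref{theta} (ii) multiply to $w$. This proves that $F_p(-1/\tau)=\tau^pF_p^\tw(\tau)$. Since $\Gamma(12n^2)$ is normal in ${\rm SL}_2(\Z)$, the function $F_p^\tw$ is modular too. This completes the proof of Theorem~\ref{main}.

\subsection{Two special cases}
Let $X$ be any arithmetic scheme of relative dimension $d$ over $Y={\rm Spec}\,\Z$, with the trivial action of $\mu_n$ for some $n\geq2$. Take $L$ trivial and $V=T\otimes\chi$, where $\chi(g)=e(1/n)$. The series
$$\widehat{\rm Ell}_n(X)=\big(\eta^2/\vartheta^*_{(0,1/n)}\big)^d\;\adeg\Phi_1$$
has complex coefficients, which are linear combinations of degrees of determinants of cohomology with their Quillen metrics. Put $g_k=G_k(\tau,0)-G_k(\tau,(0,\frac1n))$. By (\ref{trans}) and Theorem~\ref{eis} (i), it is a holomorphic modular form of weight $k$ for $\Gamma_1(n)$.

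\begin{cor}
There is a holomorphic modular form $M_X$ of weight $d+1$ for $\Gamma_1(n)$ such that
$$\widehat{\rm Ell}_n(X)=M_X+\frac12\sum_{k\ {\rm even}}G_k'(\tau,0)^+\int_{X(\C)}\ch_{k-1}(T)\exp\Big(\sum_{i\geq1}g_i\,\ch_i(T)\Big).$$
In particular, if $X(\C)$ and $X'(\C)$ have the same dimension and the same Chern numbers, then $\widehat{\rm Ell}_n(X)-\widehat{\rm Ell}_n(X')$ is a holomorphic modular form.
\end{cor}
\begin{proof}
This is (\ref{phi}), with $M_X$ the degree of the component of $\exp(\sum g_k\ach_k(T))$ in $A^{d+1}(X)$. The series $E_k(\tau,0,s)$ vanishes for odd $k$.
\end{proof}

In the second case, the generating series is a combination of derivatives of Eisenstein series with constant coefficients.

\begin{cor}\label{derham}
Let $f:X\to Y$ be as in Section 2.1, suppose that $h$ is smooth, and take $V=T$ and $L$ trivial. Then, for every $p\geq1$,
$$\Phi_p=\sum_{\theta\in I}G_p'(\tau,(0,\theta))^+\;a\Big(\int_{Z(\C)/Y(\C)}c_{d_1}(T_1)\,\ch_{p-1}(T_\theta)\Big).$$
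The same formula holds for $\Phi_p^\tw$, with $(\theta,0)$ in place of $(0,\theta)$.
\end{cor}
\begin{proof}
Here $\lambda=w=1$ and $\mathcal E=\mathcal E^\tw=\widehat c_{d_1}(T_1)$. The direct image of this class lies in $A^0(Y)$.
\end{proof}

When $f$ is smooth, the constant term of $\Phi$ is $\sum(-1)^i\ach_g(f_*\Lambda^i\Omega)$. So the constant term of Corollary~\ref{derham} is the arithmetic Gauss-Bonnet formula from which \cite{MR2} derives its results for Dirichlet characters. At the other cusp, the constant term of $\Phi_1^\tw$ is an integral combination of the classes $a\big(\log(\Gamma(\theta)/\Gamma(1-\theta))\big)$.

\subsection{A characterization of the $R$-genus}
In the non-equivariant case, the theories of analytic torsion classes are parametrized by additive genera (cf. \cite{BFL}), and changing the theory adds such a genus to $R$. So the formal properties of direct images do not single out (\ref{i2}). We show that modularity does.

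For every root of unity $\zeta$, let $P(\zeta,x)=\sum_jP_j(\zeta)x^j$ be a complex power series, and put $P_g(T)=\sum_\theta P(e(\theta),T_\theta)$. For a direct image which satisfies Theorem~\ref{LRR} with $R_g+P_g$ in place of $R_g$, the series $\Phi$ becomes
$$\Phi^P=\Phi-a\Big(\int_{Z(\C)/Y(\C)}{\rm Td}_g(T)\,\ch_g(\Theta)\,P_g(T)\Big).$$
We keep the non-holomorphic part and set $F^P=\Phi^P+(F-\Phi)$.

\begin{thm}\label{converse}
Suppose that $\adeg F_1^P$ is modular of weight $1$, for some subgroup of finite index in ${\rm SL}_2(\Z)$, whenever $n\geq1$, $X$ is a projective space over $Y={\rm Spec}\,\Z$ with a diagonal $\mu_n$-action, $V=T\otimes\chi$ and $L$ is trivial. Then $P=0$.
\end{thm}
\begin{proof}
We have $\adeg(F_1-F_1^P)=\frac12\sum_j\Delta_j$, where $\Delta_j$ is the integral over $Z(\C)$ of $\omega(\mathcal E)$ times the part of type $(j,j)$ of $P_g(T)$. The left side has weight $1$. By the count of weights in Section 4.2, $\Delta_j$ has weight $-j$.

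Nonzero functions of distinct weights for a subgroup of finite index are linearly independent. Indeed, translating a relation among them gives, at each $\tau$, a Laurent polynomial which vanishes at infinitely many numbers $c\tau+d$. Hence every $\Delta_j$ is zero.

Put $\xi=\chi(g)$. Since $n$ may be replaced by a multiple, $\xi$ can be any root of unity. We only use those $\xi$ for which $V_1=0$, so that the term of degree $0$ of $\mathcal E$ is nonzero.

Let $j\geq1$. For $X=\PP^j$ with the trivial action, $\Delta_j$ is a nonzero function times $(j+1)P_j(1)$. So $P_j(1)=0$. Now let $X=\PP^{j+1}$, and let $g$ fix a hyperplane and act by $\zeta\neq1$ on its normal bundle. The isolated fixed point does not contribute to $\Delta_j$. So $\Delta_j$ is a nonzero function times $(j+1)P_j(1)+P_j(\zeta)$, and $P_j(\zeta)=0$.

For $j=0$, take $X=\PP^1$. If the action is trivial, the constant term of $\Delta_0$ is $(1+\xi^{-1})P_0(1)$, so $P_0(1)=0$. If $g$ is the rotation by $\zeta\neq1$, the constant term is
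$$\frac{1-\xi^{-1}\zeta^{-1}}{1-\zeta^{-1}}P_0(\zeta)+\frac{1-\xi^{-1}\zeta}{1-\zeta}P_0(\zeta^{-1}).$$
It vanishes for infinitely many $\xi$, hence for all $\xi$. Taking $\xi=\zeta$ gives $P_0(\zeta)=0$ for $\zeta\neq-1$, and taking $\xi=1$ gives $P_0(-1)=0$.
\end{proof}

\section{Appendix: Fourier expansions of the Eisenstein series}
We prove Theorem~\ref{eis}, with the notations of Section 3.1. We split the sum defining $E_k$ according to the value of $m$, starting with ${\rm Re}\,s>1$.

\subsection{The terms with $m\neq0$}
For $v>0$ and $t\in\R$ we have
$$(t+iv)^{-k}|t+iv|^{-2s}=i^{-k}(v-it)^{-k-s}(v+it)^{-s}$$
and
$$(v\mp it)^{-z}=\frac{(2\pi)^z}{\Gamma(z)}\int_0^\infty \xi^{z-1}e^{-2\pi\xi(v\mp it)}d\xi.$$
So the Fourier transform in $t$ of the first function is a convolution. By Poisson summation over $l$, the terms with a fixed $m>0$ contribute $\sum_{j\in\Z}\zeta^jJ(m,j,s)q^{mj}$, where
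$$J(m,j,s)=\frac{(4\pi y)^s}{\Gamma(s)}\int_{\max(0,-j)}^\infty(\xi+j)^{k+s-1}\xi^{s-1}e^{-4\pi my\xi}\,d\xi.$$
The terms with $m<0$ are reduced to these by $(m,l)\mapsto(-m,-l)$, which replaces $u$ by $-u$ and gives a factor $(-1)^k$.

For $j\neq0$, put $v=4\pi mjy$ and substitute $\xi=|j|t$. If $j>0$, we get
$$J(m,j,s)=j^{k-1}\Big(\frac jm\Big)^s\Big(1+\frac{v^s}{\Gamma(s)}\int_0^\infty\big((1+t)^{k+s-1}-1\big)t^{s-1}e^{-vt}dt\Big).$$
This expression, and the original integral for $j<0$, are holomorphic for ${\rm Re}\,s>-1$. The sum over $m$ and $j\neq0$ converges there locally uniformly, because its terms decay exponentially in $m|j|$. At $s=0$ we obtain
\begin{equation}\label{J}
J(m,j,s)=\begin{cases}j^{k-1}\big(1+s\log\frac jm+sI_k(v)\big)+O(s^2),&j>0,\\ s\,|j|^{k-1}I_k(v)+O(s^2),&j<0.\end{cases}
\end{equation}
Notice that $I_k(v)\to0$ as $|v|\to\infty$.

The terms with $j=0$ add up to
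$$B(s)=(4\pi y)^{1-k-s}\,\frac{\Gamma(k+2s-1)}{\Gamma(s)}\sum_{m\in\alpha+\Z,\ m\neq0}\frac{{\rm sgn}(m)^k}{|m|^{k+2s-1}}.$$
The sum is continued by Hurwitz zeta functions. For $k\geq3$ we have $B(0)=0$ and $B'(0)=O(y^{1-k})$. For $k=2$ the sum is $1/s+O(1)$, so $B(0)=1/(4\pi y)$ and $B'(0)=O(y^{-1}\log y)$. We define $b_k(y)=B'(0)$ for $k\geq2$, and $b_1=0$.

For $k=1$, the function $B$ vanishes if $\alpha=0$. If $\alpha\neq0$, Lerch's formula shows that the sum is
$$\zeta(2s,\theta)-\zeta(2s,1-\theta)=1-2\theta+2s\log\frac{\Gamma(\theta)}{\Gamma(1-\theta)}+O(s^2).$$
Since $\Gamma(2s)/\Gamma(s)=\frac12(1-\gamma s)+O(s^2)$, we get
\begin{equation}\label{B}
B(s)=c_1(u)+s\Big(\log\frac{\Gamma(\theta)}{\Gamma(1-\theta)}-c_1(u)\ell(y)\Big)+O(s^2).
\end{equation}

\subsection{The terms with $m=0$}
These occur only for $\alpha=0$. Let $Z_\pm(z)$ be the sum of $|l|^{-z}$ over the $l\in\beta+\Z$ with $\pm l>0$. Hurwitz's functional equation reads
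$$L(\zeta^{\pm1},1-z)=\frac{\Gamma(z)}{(2\pi)^z}\big(e^{\pi iz/2}Z_\pm(z)+e^{-\pi iz/2}Z_\mp(z)\big).$$
For $z=k+2s$, it gives
$$L_k(\zeta,1-z)=2i^k\cos(\pi s)\,\frac{\Gamma(z)}{(2\pi)^z}\,\big(Z_+(z)+(-1)^kZ_-(z)\big).$$
Hence the terms with $m=0$ contribute
$$C(s)=\frac{(4\pi y)^s\,\Gamma(k+s)}{2\cos(\pi s)\,\Gamma(k+2s)}\,L_k(\zeta,1-k-2s).$$
Since $\Gamma'(k)/\Gamma(k)=H_{k-1}-\gamma$, we get
\begin{equation}\label{C}
C(s)=c_k(u)+s\Big(c_k(u)\ell(y)-L_k'(\zeta,1-k)-\tfrac12H_{k-1}L_k(\zeta,1-k)\Big)+O(s^2).
\end{equation}
The last two terms in the bracket add up to the coefficient of $x^{k-1}/(k-1)!$ in $-R(\zeta,x)$.

Thus $E_k$ is meromorphic for ${\rm Re}\,s>-1$ and holomorphic at $s=0$. Adding the values at $s=0$ of $C$, $B$ and the terms (\ref{J}) gives Theorem~\ref{eis} (i). Adding their derivatives, by means of (\ref{J}), (\ref{B}) and (\ref{C}), gives (ii) and (iii).

\end{document}
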